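# Illuminating fat spindle convex bodies with (7/6)ⁿ directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X ⊂ ℝⁿ have diameter at most 1. We prove that, for all large n, the intersection of the unit balls centred at the points of X can be illuminated by (7/6)ⁿ directions. This lowers the base √(3/2) = 1.2247… in the theorems of Schramm and Bezdek to 1.1666…. The new base is also smaller than 4 − 2√2 = 1.1715…, which no improvement of Schramm's spherical volume estimate can beat.

## 1. Known and new results

A direction v *illuminates* a boundary point x of a convex body K if x + tv ∈ int K for some t > 0. The *illumination number* I(K) is the least number of directions that together illuminate ∂K. For a nonempty compact X ⊂ ℝⁿ, let B[X] be the intersection of the closed unit balls centred at the points of X. When diam X ≤ 1, B[X] is called a *fat spindle convex body*. Every body W of constant width 1 is of this kind, since W = B[W].

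**Previous results.** Schramm [13] proved I(W) < 5n^{3/2}(4 + ln n)(3/2)^{n/2} for bodies of constant width. The main theorem of Bezdek [3] is

$$I(B[X])<4\sqrt{\pi/3}\;n^{3/2}(3+\ln n)(3/2)^{n/2}\qquad(\operatorname{diam}X\le1,\ n\ge 3).$$

For arbitrary convex bodies, Gorodzha [9] recently obtained the bound O(2ⁿ n ln n). In the other direction, Arman, Bondarenko and Prymak [1] constructed bodies of constant width with exponential illumination number, and Glazyrin [8] raised their base to about 1.047.

**New results.**

**Theorem 1.** *There is an n₀ such that, for every n ≥ n₀ and every nonempty compact X ⊂ ℝⁿ with diam X ≤ 1,*
$$I(B[X])\le(7/6)^n.$$
*In particular, this bound holds for all bodies of constant width.*

The result is asymptotic, and we do not compute n₀. A part of the proof also applies to other diameters.

**Theorem 2.** *Fix 0 < D < √2 and put* $\tau_D=D^2/\sqrt{(4-D^2)(4-2D^2)}$. *If diam X ≤ D, then*
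$$I(B[X])\le(1+\tau_D)^{n/2+o(n)}.$$
*In particular, I(B[X]) < 2ⁿ when diam X ≤ 1.37 and n is large.*

Every set of diameter 1 lies in a body W of constant width 1, and W is covered by I(W) smaller homothetic copies of itself (see [13]). So Theorem 1 also bounds the Borsuk number by (7/6)ⁿ for large n. The published bound, due to Schramm [13] and to Bourgain and Lindenstrauss [4], is (√(3/2) + o(1))ⁿ.

**The limit of the earlier method.** Up to subexponential factors, the arguments of [3, 13] bound I(B[X]) by 1/Vₙ. Here Vₙ is the infimum, over A ⊂ S^{n−1} of diameter at most 1, of the normalized measure of
$$A^+=\{v\in S^{n-1}:\langle v,u\rangle>0\text{ for all }u\in A\}.$$
An example of Hall, Prymak and Sujsuntinukul [10] limits this method. Take A = {(1, θ)/√2 : θ ∈ [0, ∞)^{n−1}, |θ| = 1}. Let (g₁, g) be standard normal in ℝ × ℝ^{n−1}, and let g₋ be the negative part of g. If g₋ ≠ 0, the direction of (g₁, g) lies in A⁺ only if g₁ > |g₋|. Hence
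$$V_n\le\mathbb E\,e^{-|g_-|^2/2}=(4-2\sqrt2)^{-(n-1)}.$$
Theorem 1 is therefore exponentially stronger than any bound obtainable by estimating Vₙ.

The bibliography of [2] lists two AI-originated notes, *An exponential improvement for Borsuk's problem* and *An improved upper bound for Borsuk's partition question*. I have not seen these notes and cannot quote their constants, so I claim no priority for improving the Borsuk bound itself.

**Outline.** Instead of treating one normal cone at a time, we use the interaction between different boundary points. Section 2 shows that a large illumination number produces a random boundary point that carries much information through a Gaussian channel, together with a random point of X that is strongly correlated with the noise. Section 3 bounds such Gaussian correlations in terms of the diameter, which already gives Theorem 2. Sections 4 and 5 use the information in the boundary point to increase the correlation, which gives Theorem 1.

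**Conventions.** For a random vector ξ, put ‖ξ‖ = (𝔼|ξ|²)^{1/2}. From now on, a *Gaussian vector* has law N(0, Id/n), so ‖z‖ = 1. A *Brownian motion* has law N(0, t·Id/n) at time t. For a finitely valued random vector s, let 𝓘(s) be the mutual information, in nats, between s and s + z, where z is an independent Gaussian vector. Shannon's capacity bound reads

$$\mathcal I(s)\le\tfrac n2\ln(1+\|s\|^2).\tag{1}$$

## 2. Reduction to a problem about random vectors

Let s, w, z be random vectors in ℝⁿ, and put
$$r=\|s\|,\qquad h=1-\|w\|^2,\qquad\kappa=\mathbb E\langle w,s\rangle,\qquad b=\mathbb E\langle w,z\rangle.$$
For 0 < D < √2 and δ ≥ 0, call (s, w, z) a *(D, δ)-triple* if the following hold.

- **(a)** The vectors s and w are finitely valued and have mean zero. The values of w form a set of diameter at most D. The vector z is Gaussian and independent of s.
- **(b)** 𝔼⟨w′, s′⟩ ≤ κ + δ for every coupling (w′, s′) of the laws of w and s.
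- **(c)** $b\ge\sqrt{\kappa^2+r^2h}-\delta$.

Comparing w with an independent copy shows that (a) implies ‖w‖² ≤ D²/2. Thus h ≥ 1 − D²/2 > 0.

**Proposition 3.** *Fix 0 < D < √2 and 0 < R₁ < R. There is a sequence δₙ → 0 such that the following holds for all large n. If diam X ≤ D and I(B[X]) > e^{Rn}, then there is a (D, δₙ)-triple with 𝓘(s) ≥ R₁n.*

*Proof.* Put K = B[X], which has interior points by Jung's theorem. Put ε = 1/n and θ = (R − R₁)/4, and fix a positive integer T with 1/T + D/√2 < 1. All error terms below depend only on n, D, R₁ and R.

**Step 1: discretization.** Choose an ε-net P ⊂ ∂K with |P| ≤ (2n + 1)ⁿ, and a finite ε-net X₀ ⊂ X. For x ∈ P, the set
$$X(x)=\{y\in X_0:|x-y|\ge1-2\varepsilon\}$$
is nonempty. Say that a unit vector v *serves* x if ⟨v, x − y⟩ > 2ε for all y ∈ X(x).

Suppose v serves x, and let x′ ∈ ∂K satisfy |x′ − x| ≤ ε. Every y′ ∈ X with |x′ − y′| = 1 is within ε of a point of X(x), so ⟨v, x′ − y′⟩ > 0. By compactness of X, we get max_{y′∈X} |x′ − tv − y′| < 1 for small t > 0. Thus −v illuminates x′.

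Suppose that for every nonempty S ⊂ P some vector served at least e^{−(R−θ)n}|S| points of S. Choosing such vectors greedily would give I(K) ≤ 1 + e^{(R−θ)n} ln|P| ≤ e^{Rn} for large n. Hence there is a nonempty S ⊂ P such that

$$\text{each unit vector serves fewer than }e^{-(R_1+3\theta)n}|S|\text{ points of }S.\tag{2}$$

**Step 2: choice of a channel.** Let z be a Gaussian vector, with density φ. For 0 ≤ σ ≤ T, put $q_\sigma(\xi)=|S|^{-1}\sum_{x'\in S}\varphi(\xi-\sigma x')$. For x ∈ S, put
$$\ell_\sigma(x,z)=\ln\frac{\varphi(z)}{q_\sigma(\sigma x+z)}=-\ln\frac1{|S|}\sum_{x'\in S}e^{-n\sigma^2|x-x'|^2/2-n\sigma\langle z,x-x'\rangle}.$$
Since |x − x′| ≤ 2, we have |∇_z ℓ| ≤ 2Tn and |∂_σ ℓ| ≤ n(4T + 2|z|). By the Gaussian Poincaré inequality, ℓ_σ(x, z) has variance at most 4T²n for fixed x. Its mean $\bar\ell_\sigma(x)$ vanishes at σ = 0, and changes by at most 4T + 2 when σ changes by 1/n.

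For each x ∈ S, take the largest σ ∈ {0, 1/n, …, T} with $\bar\ell_\sigma(x)\le(R_1+\theta)n$. One value of σ is shared by a subset S′ with |S′| ≥ |S|/(Tn + 1). Fix this σ. From now on, let x be uniform on S′ and independent of z, and put Y = σx + z.

The density of Y is at most (Tn + 1)q_σ. So if σ < T, the maximality of σ gives, for large n,

$$\mathcal I(\sigma x)\ge(R_1+\theta)n-(4T+2)-\ln(Tn+1)\ge R_1n.\tag{3}$$

Next we use the change of measure from the strong converse of coding theory. By Chebyshev's inequality, ℓ_σ(x, z) ≤ (R₁ + 2θ)n outside an event of probability at most 4T²/(θ²n). Where this inequality holds, φ(Y − σx) ≤ e^{(R₁+2θ)n} q_σ(Y). Together with (2), this shows that every Borel map v: ℝⁿ → S^{n−1} satisfies

$$\mathbb P\bigl(v(Y)\text{ serves }x\bigr)\le\frac{4T^2}{\theta^2n}+(Tn+1)e^{-\theta n}=o(1).\tag{4}$$

**Step 3: choice of a point of X.** Let π_ξ be the conditional law of x given Y = ξ. Choose probability vectors λ_{ξ,x′} on X(x′), for x′ ∈ S′, to minimize the length of
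$$e(\xi)=\sum_{x'\in S'}\pi_\xi(x')\sum_{y\in X(x')}\lambda_{\xi,x'}(y)\,(x'-y).$$
Taking the minimizer λ of least Euclidean norm makes this choice Borel in ξ.

Put v(ξ) = e(ξ)/|e(ξ)|, with a fixed arbitrary value when e(ξ) = 0. The attainable sums form a convex set, and e(ξ) is its point nearest to the origin. So when e(ξ) ≠ 0,
$$|e(\xi)|=\sum_{x'}\pi_\xi(x')\min_{y\in X(x')}\langle v(\xi),x'-y\rangle\le2\varepsilon+\pi_\xi\{x':v(\xi)\text{ serves }x'\}.$$
By (4), 𝔼|e(Y)| = o(1). Since |e| ≤ 1, also ‖e(Y)‖ = o(1).

Given (x, z), sample y from λ_{Y,x}, and put u = x − y. Then

$$1-2\varepsilon\le|u|\le1,\qquad\bigl\|\mathbb E[u\mid Y]\bigr\|=o(1).\tag{5}$$

If σ = T, then
$$1-o(1)=\|u-\mathbb E[u\mid Y]\|\le\|x-Y/T\|+\|y-\mathbb Ey\|\le1/T+D/\sqrt2,$$
which is false for large n. Hence σ < T and (3) holds. In particular, σ > 0.

**Step 4: the triple.** Translate X and K so that 𝔼x = 0. This changes Y only by a constant. Put s = σx and w = 𝔼y − y. We check that (s, w, −z) is a (D, o(1))-triple. Condition (a) is clear.

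Let (x′, y′) be any coupling of the laws of x and y. Since x′ ∈ B[X] and y′ ∈ X,
$$\mathbb E|x'-y'|^2\le1\le\mathbb E|x-y|^2+4\varepsilon.$$
Expanding the squares gives (b) with error 2Tε. The independent coupling then gives κ ≥ −2Tε.

Put A = 𝔼⟨x + w, s⟩ = r²/σ + κ, so that A ≥ −2Tε. We have x + w = u − 𝔼u, 𝔼Y = 0 and ‖Y‖ ≤ 2T + 1. By (5),
$$b=\mathbb E\langle w,-z\rangle=A-\mathbb E\langle u,Y\rangle=A+o(1).$$
Also ‖x + w‖² = 1 − o(1) by (5), and r ≤ 2T. Hence
$$A^2=\kappa^2+r^2\bigl(\|x+w\|^2-\|w\|^2\bigr)=\kappa^2+r^2h+o(1).$$
These relations give (c). ∎

## 3. Gaussian correlation and diameter

**Lemma 4.** *Let w have mean zero and take values in a finite set of diameter at most D. Let g be a Gaussian vector, coupled with w in any way, and put ω = 𝔼⟨w, g⟩. Then*

$$\eta\,\omega^2+(1-\eta^2)\|w\|^2\le(2-\eta^2)D^2/4\qquad(0\le\eta\le1).\tag{6}$$

*Proof.* By Brenier's theorem [5], there is a gradient f of a convex function such that f(g) has the law of w and maximizes the correlation with g among all couplings. In particular, 𝔼⟨f(g), g⟩ ≥ |ω|.

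Write f = Σ_{j≥1} f_j for the decomposition by Hermite degree, and put F_j = ‖f_j(g)‖². Let O and E be the sums of F_j over odd and even j, respectively. Then
$$O+E=\|w\|^2,\qquad F_1\ge\omega^2,\qquad O=\tfrac14\|f(g)-f(-g)\|^2\le D^2/4.$$

The map f̃(ξ) = −f(−ξ) is also the gradient of a convex function, and f̃_j = (−1)^{j+1} f_j. For 0 < t < 1, let
$$P_tf(\xi)=\mathbb Ef\bigl(t\xi+\sqrt{1-t^2}\,g\bigr)=\sum_jt^jf_j(\xi).$$
Both P_t f and P_t f̃ are smooth gradients of convex functions, so their Jacobian matrices are symmetric and positive semidefinite. As in Hu's correlation inequality [11], it follows that
$$0\le\frac1n\,\mathbb E\operatorname{tr}\bigl(\nabla P_tf(g)\,\nabla P_t\tilde f(g)\bigr)=\sum_j(-1)^{j+1}j\,t^{2j}F_j.$$
Thus the function η ↦ Σ_j (−1)^{j+1} η^j F_j is nondecreasing on [0, 1]. Comparing its values at 1 and at η gives O − E ≥ ηω² − η²E. Substituting E = ‖w‖² − O, we obtain
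$$\eta\,\omega^2+(1-\eta^2)\|w\|^2\le(2-\eta^2)O\le(2-\eta^2)D^2/4.\qquad∎$$

**Proof of Theorem 2.** Take η² = (4 − 2D²)/(4 − D²). The right side of (6) then equals 1 − η², and (1 − η²)/η = τ_D. So every (D, δ)-triple has b² ≤ τ_D h. By (c),

$$r\le\sqrt{\tau_D}+\delta/\sqrt{1-D^2/2}.\tag{7}$$

By (1), every (D, o(1))-triple has 𝓘(s) ≤ (n/2) ln(1 + τ_D) + o(n). Now apply Proposition 3 with any R > R₁ > ½ ln(1 + τ_D). For D = 1.37 we have 1 + τ_D < 3.6 < 4. ∎

For the rest of the paper, D = 1. With h = 1 − ‖w‖², inequality (6) reads ηω² ≤ h − ½ + η²(¾ − h). Optimizing over η gives

$$\omega^2\le\Omega(h):=\begin{cases}\sqrt{(h-\frac12)(3-4h)},&\frac12\le h\le\frac58,\\[2pt]\frac14,&\frac58\le h\le1.\end{cases}\tag{8}$$

## 4. An inequality from Gaussian filtering

Unmarked integrals are over [0, 1].

**Lemma 5.** *Let 0 < μ < 1 and L > 0. Let c and Ψ be absolutely continuous functions on [0, 1], and let G be a nonzero continuous function. Assume that*
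$$c(1)=\Psi(1)=0,\qquad\Psi>0\text{ on }[0,1),\qquad c^2\le\mu\Psi,\qquad c'\le G\text{ a.e.}$$
*Put*
$$\Gamma=\Bigl(\int G^2\Bigr)^{1/2},\quad\Theta=\Psi-c^2,\quad H=\frac{L+\Psi'}2-cG,\quad J=\int\frac{H^2}{\Theta},$$
*and assume that 0 ≤ c(0) ≤ Γ. Then every (1, δ)-triple satisfies*

$$\begin{aligned}\frac{2L}n\,\mathcal I(s)\le{}&\Gamma^2+J+\mu(1-h)+(1-\mu)\Omega(h)+\Psi(0)r^2\\&-2\sqrt{\Gamma^2-c(0)^2}\;r\sqrt h+(4\Gamma+2c(0))\delta.\end{aligned}\tag{9}$$

*Proof.* **Step 1: the filtering process.** Put a = G/Γ. Let B′ be a Brownian motion independent of (s, w, z), and set
$$B_t=B'_t+\Bigl(\int_0^ta\Bigr)\Bigl(z-\int a\,dB'\Bigr).$$
This replaces the Gaussian component ∫ a dB′ of B′ by z. So B is a Brownian motion independent of s, and 𝔼⟨w, ∫ f dB⟩ = b ∫ fa for every deterministic f ∈ L²[0, 1].

Let (𝓕_t) be the filtration generated by the process ts + B_t, and put
$$m_t=\mathbb E[s\mid\mathcal F_t],\qquad\Sigma_t=\operatorname{Cov}(s\mid\mathcal F_t),\qquad M(t)=\mathbb E\operatorname{tr}\Sigma_t.$$
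Thus m₀ = 0 and M(0) = r². In convex geometry this process is known as Eldan's stochastic localization [7]. We use three classical facts: the innovation theorem and the filtering equation [12, Chapters 7–9], and Duncan's formula [6]. In our normalization they say:

- $\beta_t=B_t+\int_0^t(s-m_{t'})\,dt'$ is an (𝓕_t)-Brownian motion;
- $dm_t=n\Sigma_t\,d\beta_t$;
- $\mathcal I(s)=\frac n2\int M$.

The second fact gives

$$M'=-n\,\mathbb E\operatorname{tr}\Sigma_t^2\le-M^2.\tag{10}$$

Put p(t) = 𝔼⟨w, s − m_t⟩. Sample s′ from the conditional law of s given 𝓕_t, conditionally independently of w. Then s′ has the law of s, and 𝔼⟨w, s′⟩ = 𝔼⟨w, m_t⟩. So (b) gives

$$p(t)\ge-\delta.\tag{11}$$

Put k = ba + p. By the definition of β, every deterministic f ∈ L²[0, 1] satisfies

$$\mathbb E\Bigl\langle w,\int f\,d\beta\Bigr\rangle=\int fk.\tag{12}$$

**Step 2: three inequalities.** If ∫ f² = 1, then ∫ f dβ is a Gaussian vector. Hence (8) and (12) give

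$$\Omega(h)\ge\int k^2.\tag{13}$$

Next let Z = ∫ c dm. Integration by parts gives Z = c(0)s + ∫ c′(t)(s − m_t) dt. This formula and the Itô isometry yield
$$\mathbb E\langle w,Z\rangle=c(0)\kappa+\int c'p,\qquad\mathbb E\Bigl\langle Z,\int f\,d\beta\Bigr\rangle=\int fcM,$$
$$\|Z\|^2=-\int c^2M'=c(0)^2r^2+\int(c^2)'M.$$
The map f ↦ ∫ f dβ is an isometry, so Bessel's inequality gives ‖μw + Z‖² ≥ ∫ (μk + cM)². Expanding and dividing by μ, we get

$$\mu(1-h)+2c(0)\kappa+\frac{c(0)^2}\mu r^2\ge\int\Bigl[\mu k^2+2ckM+\frac{c^2}\mu M^2-2c'p-\frac{(c^2)'}\mu M\Bigr].\tag{14}$$

Finally, ψ = Ψ − c²/μ is nonnegative and vanishes at 1. By (10),

$$\psi(0)r^2=-\int(\psi M)'\ge\int\bigl[\psi M^2-\psi'M\bigr].\tag{15}$$

**Step 3: combining them.** Add (14), (15) and 1 − μ times (13):

$$\begin{aligned}&\mu(1-h)+(1-\mu)\Omega(h)+2c(0)\kappa+\Psi(0)r^2\\&\qquad\ge\int\bigl[(k+cM)^2+\Theta M^2-2c'p-\Psi'M\bigr].\end{aligned}\tag{16}$$

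Since (k + cM)² ≥ 2G(ba + p + cM) − G², the integrand is at least
$$2bGa-G^2+2(G-c')p+LM+(\Theta M^2-2HM).$$
The last bracket is at least −H²/Θ. Also ∫ Ga = Γ. Since G − c′ ≥ 0 and ∫ (G − c′) ≤ Γ + c(0), inequality (11) shows that the right side of (16) is at least
$$2b\Gamma-\Gamma^2-2(\Gamma+c(0))\delta+L\int M-J.$$
By (c) and the Cauchy–Schwarz inequality,
$$\Gamma b\ge\Gamma\sqrt{\kappa^2+r^2h}-\Gamma\delta\ge c(0)\kappa+\sqrt{\Gamma^2-c(0)^2}\;r\sqrt h-\Gamma\delta.$$
The terms containing κ cancel, and Duncan's formula gives (9). ∎

## 5. Proof of Theorem 1

**Proposition 6.** *If δ ≤ 10⁻⁴, then every (1, δ)-triple satisfies (2/n) 𝓘(s) ≤ 0.3081 + 3δ.*

*Proof.* If r ≤ 0.6, then (1) gives (2/n) 𝓘(s) ≤ ln 1.36 < 0.3075. By (7), r ≤ 6^{−1/4} + √2 δ < 0.64. So we may assume 0.6 ≤ r ≤ 0.64.

**Step 1: the test functions.** Terminating decimals below are exact. Put
$$\mu=0.32^2=0.1024,\quad L=1.1,\quad C=\frac{2.6301}{2.85^2},\quad N(t)=2.6+t,\quad U(t)=\frac{19+14t}{30}.$$
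Define c, Ψ and G by the first three rows of the table. The last two rows follow by direct computation.

| | 0 ≤ t ≤ 1/4 | 1/4 ≤ t ≤ 1 |
|---|---|---|
| $c$ | $0.06+0.72t$ | $0.32\sqrt{(1-t)U}$ |
| $\Psi$ | $c^2+LN-CN^2$ | $(1-t)U$ |
| $G$ | $0.72$ | $0.72\sqrt{(1-t)/U}$ |
| $\Theta$ | $LN-CN^2$ | $0.8976\,(1-t)U$ |
| $H$ | $L-CN$ | $(\frac7{15}-0.2304)(1-t)$ |

We check the hypotheses of Lemma 5.

- At t = 1/4, both columns give c = 0.24, Ψ = 0.5625 and G = 0.72. Also c(1) = Ψ(1) = 0.
- On [1/4, 1), we have c² = μΨ > 0 and Ψ′ = −1.1 + (14/15)(1 − t) < 0. Hence c′ < 0 < G.
- On [0, 1/4], we have c′ = G. The condition c² ≤ μΨ is equivalent to (1 − μ)c² ≤ μΘ. It holds because c increases, Θ decreases, and there is equality at t = 1/4.

The integrals are elementary. Put
$$\Lambda=\int_{1/4}^1\frac{1-t}{U}\,dt=\frac{495}{98}\ln\frac{22}{15}-\frac{45}{28}=0.3273588\ldots$$
Then
$$\begin{aligned}\Gamma^2&=0.5184\,(\tfrac14+\Lambda)=0.2993028\ldots,\\J&=1.1\ln\tfrac{57}{52}-\tfrac C4+\frac{(7/15-0.2304)^2}{0.8976}\,\Lambda=0.0403957\ldots,\\\Psi(0)&=0.0036+2.86-6.76\,C=0.674683\ldots\end{aligned}$$
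In particular, c(0) = 0.06 ≤ Γ, and
$$\Gamma^2+J<0.3397,\quad\Psi(0)<0.6747,\quad2\sqrt{\Gamma^2-c(0)^2}>1.0875,\quad4\Gamma+2c(0)<3.$$
Lemma 5 now gives 1.1 · (2/n) 𝓘(s) ≤ Φ(r, h) + 3δ, where
$$\Phi(r,h)=0.3397+0.1024(1-h)+0.8976\,\Omega(h)+0.6747\,r^2-1.0875\,r\sqrt h.$$

**Step 2: maximizing Φ.** The function Φ is convex in r, and it decreases in h for h ≥ 5/8. So it suffices to consider r ∈ {0.6, 0.64} and 1/2 ≤ h ≤ 5/8.

Put Δ = h − 0.59, so |Δ| ≤ 0.09. Then Ω² = 0.0576 + 0.28Δ − 4Δ², and therefore
$$\Omega\le\frac{\Omega^2+0.24^2}{0.48}=0.24+\frac7{12}\Delta-\frac{25}3\Delta^2.$$
We have √0.59 = 0.768114… and 1/(2√0.59) = 0.650944…, and the second derivative of √h is at least −0.71 for h ≥ 1/2. Taylor's theorem gives
$$\sqrt h\ge0.7681+0.651\Delta-0.4\Delta^2.$$
Consequently,
$$\Phi(r,h)\le0.597108+0.4212\Delta-7.48\Delta^2+0.6747r^2-1.0875\,r\,(0.7681+0.651\Delta-0.4\Delta^2).$$
At the two endpoints this yields
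$$\begin{aligned}\Phi(0.6,h)&\le0.33882+0.004|\Delta|-7.2\Delta^2,\\\Phi(0.64,h)&\le0.33887+0.032|\Delta|-7.2\Delta^2.\end{aligned}$$
Both right sides are at most 0.33887 + 0.032²/28.8 < 0.33891 = 1.1 · 0.3081. ∎

**Proof of Theorem 1.** Apply Proposition 3 with D = 1, R₁ = 0.1541 and R = ln(7/6) = 0.154150…. If n is large and I(B[X]) > (7/6)ⁿ, we obtain a (1, δₙ)-triple with (2/n) 𝓘(s) ≥ 0.3082. This contradicts Proposition 6 once 3δₙ < 10⁻⁴. ∎
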